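\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathsf L}
\newcommand{\la}{\lessapprox}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\begin{document}
\title{Rayleigh gases with short and long range interactions:\\
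the linear Landau equation on the kinetic time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the linear Landau equation from Newton's equations for a tagged particle in a
three-dimensional Rayleigh gas. The convergence holds on every bounded interval of kinetic time,
and the gas need not be in equilibrium. For compactly supported potentials it holds whenever the
coupling tends to zero and the kinetic time diverges. This covers the grazing, weak coupling and
mean field scalings. At high density we also treat, without any cutoff at large distances,
potentials decaying like $|x|^{-a}$ for every $a\ge1$. For Coulombian decay this yields the
Coulombian logarithm. The previous result on the kinetic time scale required dimension at least
four, a Maxwellian gas, compact support and the mean field scaling.
\end{abstract}

\tableofcontents

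\section{Introduction}

We study a tagged particle $(X,V)$ in a Rayleigh gas in $\R^3$, that is, the system
\begin{equation}\label{newton}
\begin{aligned}
\dot X&=V, &\qquad \dot V&=\eps\sum_j\nabla\Phi(Y_j-X),\\
\dot Y_j&=W_j, & \dot W_j&=-\eps\nabla\Phi(Y_j-X).
\end{aligned}
\end{equation}
Only the initial state is random. For weak interactions, $V$ is expected to become a diffusion
governed by the linear Landau equation.

Nota, Vel\'azquez and Winter \cite[Theorems 4.1, 4.5, 4.8]{NVW} computed the friction and
diffusion coefficients for potentials decaying faster than $1/|x|$, for Coulombian potentials and
for grazing collisions. Their theorems concern an approximate model: the gas is replaced by a
Gaussian field, its response is linearized, and the tagged particle is held on a straight line.
This approximation is justified formally, for vanishing macroscopic times.

Here we prove convergence for \eqref{newton} itself, for macroscopic times of any finite length.
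Theorem~\ref{thm:short} treats compactly supported potentials in the whole range of scalings. In
particular it settles the three-dimensional case left open by Bodineau and Le Bris \cite{BL}.
Theorem~\ref{thm:long} treats untruncated power law and Coulombian tails, but only at high density.
We prove nothing about gases whose scatterers interact with one another.

Section~\ref{sec:frame} describes the model and the limit equation. The results are stated and
compared with earlier work in Section~\ref{sec:results}, and proved in Section~\ref{sec:proofs}.
Two appendices collect standard probabilistic facts.

\section{Mathematical framework}\label{sec:frame}

\subsection{Scaling and random particle configurations}

In \cite{NVW} the gas has density one and the potential is $\eps\Phi(x/L)$. Dividing lengths and
times by $L$ gives \eqref{newton} with density $n=L^3$. We put
\[
\theta=\eps\sqrt n=\eps L^{3/2}.
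\]
The initial configuration $\omega=\sum_j\delta_{(y_j,w_j)}$ is a Poisson process with intensity
$\mu=n\,dy\,g(w)dw$, and $\Pi$ denotes its law. We take $X_0=0$. The velocity $V_0$ is independent
of $\omega$ and has a fixed law. The probability density $g$ is a fixed Schwartz function, and each
result uses one of the following conditions.
\begin{itemize}
\item[(G1)] $g=e^{-U}>0$, and every derivative of $U$ grows at most polynomially.
\item[(G2)] $|\hat g(k)|\le Ce^{-|k|^\gamma}$ for some $\gamma\in(0,1]$.
\end{itemize}
Both hold for every finite mixture of Maxwellians. The Fourier transform is the unitary one.

\subsection{Interaction potentials and dynamics}

The potential $\Phi$ is smooth, radial and not identically zero. It has \emph{decay $a>1$} if
\begin{equation}\label{decay}
|\nabla^j\Phi(x)|\le C_j(1+|x|)^{-a-j}\qquad\text{for all }j\ge0 .
\end{equation}
Lowering $a$, we may always assume $a<3/2$. We call $\Phi$ \emph{Coulombian}, and set $a=1$, if
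$\Phi-A(1+|x|^2)^{-1/2}$ satisfies \eqref{decay} with an exponent larger than one, for some
$A\neq0$. In both cases $|\hat\Phi(k)|\le C|k|^{a-3}$ and $\hat\Phi$ decays rapidly at infinity. In
the Coulombian case $|k|^2\hat\Phi(k)\to A\sqrt{2/\pi}$ as $k\to0$.

For long range potentials the force in \eqref{newton} is understood as $\dot V=F(X_t,t)+\M_t$,
where
\begin{equation}\label{split}
\begin{aligned}
F(x,t)&=\eps\int\nabla\Phi(y+wt-x)\,d(\omega-\mu),\\
\M_t&=\eps\sum_j\big(\nabla\Phi(Y_j(t)-X_t)-\nabla\Phi(y_j+w_jt-X_t)\big).
\end{aligned}
\end{equation}
For $a>1$ this amounts to summing over large balls, as in \cite{NSV,NVW}. For $a=1$ the term $\mu$
is a neutralizing background. The field $F$ has a smooth version. The series $\M$ converges
absolutely and is locally Lipschitz in the path $X$ (see the derivation of \eqref{memory} below).
Hence there is a unique maximal solution.

\subsection{The limit equation}

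Let $B(u)=|u|^{-1}(I-u\otimes u/|u|^2)$ and
$\kappa(\Phi)=\pi^2\int_0^\infty r^3|\hat\Phi(r)|^2dr$. When $\kappa(\Phi)$ is finite,
Plancherel's theorem gives
\begin{equation}\label{planch}
\int_0^\infty\!\!\int\nabla\Phi(x)\otimes\nabla\Phi(x+su)\,dx\,ds
=\pi\int k\otimes k\,|\hat\Phi(k)|^2\delta(k\cdot u)\,dk=\kappa(\Phi)B(u).
\end{equation}
For $\kappa>0$ set
\[
D=\kappa\,B*g,\qquad \G\varphi=D:\nabla^2\varphi+2(\dv D)\cdot\nabla\varphi .
\]
The matrix $D$ is positive definite and bounded with all its derivatives. Thus $\G$ generates a
unique diffusion $\mathcal V$ with $\mathcal V_0=V_0$. The law of
$(\int_0^t\mathcal V_sds,\mathcal V_t)$ is a weak solution of the linear Landau equation
\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=\dv_v\big(D\nabla_vf-(\dv D)f\big).
\end{equation}

\begin{definition}
The \emph{kinetic limit holds with time scale $T$ and constant $\kappa$} if the following is true
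for every $t_*>0$. The solution of \eqref{newton} exists on $[0,t_*T]$ with probability tending to
one, and $(T^{-1}X_{Tt},V_{Tt})$ converges in law in $C([0,t_*];\R^6)$ to
$(\int_0^t\mathcal V_sds,\mathcal V_t)$.
\end{definition}

\section{Kinetic limits: main results}\label{sec:results}

\subsection{Interactions with compact support}

\begin{theorem}\label{thm:short}
Assume (G1), and let $V_0$ have an absolutely continuous law. Let $\Phi$ be supported in the unit
ball. If $\eps\to0$ and $\theta\to0$, with no relation between them, then the kinetic limit holds
with $T=\theta^{-2}$ and $\kappa=\kappa(\Phi)$.

Moreover, there are absolute constants $N_0,c_0>0$ such that $\Phi$ may vary with $(\eps,\theta)$,
provided $\|\Phi\|_{C^{N_0}}\le(\eps+\theta)^{-c_0}$ and $\kappa(\Phi)\to\kappa\in(0,\infty)$.
\end{theorem}

\begin{remark}
The hypotheses read $\eps\to0$ and $\eps^2L^3\to0$. This is the whole regime in which \cite{NVW}
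predicts a Landau equation, for $L\gg1$ as well as for $L\lesssim1$. The coefficients $D$ and
$-\dv D$ are the $D_g$ and $\Lambda_g$ of \cite[Theorem 4.1(I)]{NVW}. The noise has covariance
$2D$, so \eqref{landau} does not carry the factor $\frac12$ written there.
\end{remark}

\begin{remark}
The closest result is \cite[Theorem 1]{BL}. It gives the diffusion limit in dimension $d\ge4$, for
Maxwellian $g$ and $n=1/\eps$, with an even $C^3_c$ potential on a large torus. That paper
identifies scatterers of small relative velocity as the obstruction in dimension three. For fixed
obstacles, where this obstruction is absent, see \cite{KP,DGL}. For a dilute gas in equilibrium see
\cite{Ca}. For mutually interacting scatterers with mean field scaling there are results on shorter
times \cite{DS} and for a truncated hierarchy with added noise \cite{DL}.
\end{remark}

\subsection{Long range and Coulombian interactions}

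\begin{theorem}\label{thm:long}
There is an absolute constant $N_1$ with the following property. Assume (G2), let $V_0$ have any
law, and let $\theta\to0$ with $\eps\le\theta^{N_1}$.
\begin{itemize}
\item[(I)] If $\Phi$ has decay $a>1$, the kinetic limit holds with $T=\theta^{-2}$ and
$\kappa=\kappa(\Phi)$.
\item[(II)] If $\Phi$ is Coulombian, the kinetic limit holds with
\[
T=\frac1{2\theta^2\log(1/\theta)},\qquad \kappa=2\pi A^2 .
\]
\end{itemize}
\end{theorem}

At arbitrary density, Theorem~\ref{thm:short} gives the same equations under a polynomially large
cutoff. Let $\vartheta$ be smooth, radial, supported in the unit ball and equal to one near the
origin.

\begin{corollary}\label{cor}
Let $g$, $V_0$, $\eps$, $\theta$ be as in Theorem~\ref{thm:short}. Take the potential
$\Phi(x)\vartheta(x/R)$, where $R\to\infty$ and $R\le(\eps+\theta)^{-c_1}$ for a small absolute
constant $c_1$. If $\Phi$ has decay $a>1$, the conclusion of (I) holds. If $\Phi$ is Coulombian,
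the kinetic limit holds with $T=(\theta^2\log R)^{-1}$ and $\kappa=2\pi A^2$.
\end{corollary}

\begin{remark}
The condition $\eps\le\theta^{N_1}$ says that $n$ is at least a fixed power of $1/\theta$. The
Gaussian model of \cite{NVW} corresponds to $n=\infty$. We expect Theorem~\ref{thm:long} to hold at
all densities, but we do not prove this. Our argument needs the deflection of every scatterer to
stay small up to time $T$.
\end{remark}

\begin{remark}
Long range Lorentz gases are analysed in \cite{NSV}. Le Bihan \cite{LB} obtains the Coulombian
logarithm for the equilibrium fluctuations of a dilute, fully interacting gas of $N$ particles,
with a cutoff radius growing more slowly than a power of $\log\log N$. Ayi \cite{Ay} derives a
linear Boltzmann equation for potentials of infinite range with superexponential decay.
\end{remark}

\section{Proofs}\label{sec:proofs}

Both proofs verify the martingale criterion of Appendix~\ref{app:mart}. We fix $t_*$ and a large
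$K$. By approximation in total variation we assume that $V_0$ is bounded and, in
Subsection~\ref{ss:short}, that it has a bounded density. Implicit constants may depend on these
data, on $g$, on $\Phi$ and on a test function. Expectations involving stopping times are estimated
uniformly in the stopping time.

\subsection{Interactions with compact support}\label{ss:short}

We first show that the gas seen from the tagged particle has bounded density with respect to $\Pi$
as long as the entropy production is bounded. This replaces the a priori bound that the Gibbs
measure provides in equilibrium \cite{BGS,BL}; the identity behind it is that of the fluctuation
theorem \cite{ES}. It lets us estimate recollisions by running the dynamics backwards from a Poisson
configuration. We then use perturbed test functions (see \cite{EK}), with a corrector in which the
diffusion of $V$ damps the resonance with slow scatterers. Such damping is exploited in \cite{DL},
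where it comes from an added noise. Here the dynamics itself has to produce it.

Put
\[
\lambda=(\theta^2+\eps)^{1/3},\qquad\text{so that}\qquad \theta\le\lambda^{3/2},\quad\eps\le\lambda^3 .
\]
Let $\delta>0$ be a sufficiently small absolute constant. In this subsection $\la$ means $\lesssim$
up to a factor $\lambda^{-C\delta}$ with $C$ absolute, and $D$ is defined with
$\kappa=\kappa(\Phi)$.

\subsubsection{The gas seen from the tagged particle}

Let
\[
\omega_t=\sum_j\delta_{(Y_j(t)-X_t,W_j(t))},\qquad
\Sigma_t=\sum_j\big(U(W_j(t))-U(w_j)\big),\qquad Z_t=(V_t,\Sigma_t)\in\R^4,
\]
and $\zeta=t_*T\wedge\inf\{t:|Z_t|\ge K\}$. Only finitely many scatterers interact before $\zeta$.

\begin{lemma}\label{lem:dens}
For every $t$ and every measurable $H\ge0$,
\[
\E\big[\one_{t<\zeta}H(V_t,\omega_t)\big]\lesssim\int_{|v|\le K}\E_\Pi H(v,\omega)\,dv .
\]
\end{lemma}

\begin{proof}
Consider first the system on a large torus. Given the number of scatterers, the flow of
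$(V,(Y_j-X,W_j)_j)$ preserves Lebesgue measure. Moreover
$\prod_jg(w_j)=e^{\Sigma_t}\prod_jg(W_j(t))$. This proves the inequality on the torus, with constant
$e^K$ times the supremum of the density of $V_0$.

Couple the two systems by periodizing the restriction of $\omega$ to a large cube. The free lines
meeting a given bounded region of space-time have finite $\mu$-measure, and the deflections up to
time $t$ are at most $C\eps t^2$. So the two stopped systems agree in any bounded region with
probability tending to one as the cube grows. The inequality follows for local events. These form a
generating algebra, and both sides are finite measures.
\end{proof}

We write $z=(v,\Sigma)$ and $u=w-v$. A \emph{kernel} is a smooth function $h(x,w,z)$ whose
derivatives decay rapidly in $x$ and grow at most polynomially in $w$. Set
\[
\av h=\int h\,dx\,g(w)dw,\qquad [h]_t=\eps\int h(x,w,Z_t)\,d(\omega_t-\mu),\qquad
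h^s(x,w,z)=h(x+su,w,z).
\]
Our kernels are finite sums of terms in which $\Sigma$ enters only through a derivative of the test
function $\varphi(z)$. This is a bounded factor which can be taken out of the brackets. We apply
Lemma~\ref{lem:dens} to each such term separately.

With $\psi(x,w)=(\nabla\Phi(x),-\nabla U(w)\cdot\nabla\Phi(x))$, the equations of motion give
\begin{equation}\label{motion}
\begin{gathered}
\dot Z=[\psi],\qquad \frac d{dt}[h]=[u\cdot\nabla_xh]+\I[h],\\
\I[h]=[\psi]\cdot[\nabla_zh]-\theta^2\av{\nabla\Phi\cdot\nabla_wh}-\eps[\nabla\Phi\cdot\nabla_wh].
\end{gathered}
\end{equation}
We extend $\I$ to products of brackets by the Leibniz rule. For a process $A$ put
$\|A\|_p=\sup_t\E[\one_{t<\zeta}|A_t|^p]^{1/p}$. For a kernel put
\[
|h|_0=\sup_{|z|\le K}\max_{2\le p\le6}\lambda^{\frac32-\frac3p}\av{|h|^p}^{1/p},\qquad
|h|_1=|h|_0+|u\cdot\nabla_xh|_0+\lambda^{3/2}|\nabla_{w,z}h|_0 .
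\]

\begin{lemma}\label{lem:mom}
For $2\le p\le6$ and $0\le m\le3$,
\begin{align}
\|[h]\|_p&\lesssim\theta^{2/p}\lambda^{\frac32-\frac3p}|h|_0,\label{m1}\\
\big\|[h_1]\cdots[h_m]\,\I[h]\big\|_1&\lesssim\theta^2\lambda^{3m/2}|\nabla_{w,z}h|_0\prod_i|h_i|_0,\label{m2}\\
\E\sup_{t\le\zeta}[h]_t^4&\lesssim\lambda^3|h|_1^4 .\label{m3}
\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:dens} and \eqref{rosenthal} bound $\|[h]\|_p$ by the supremum over $z$ of
$\theta\av{h^2}^{1/2}+\theta^{2/p}\eps^{1-2/p}\av{|h|^p}^{1/p}$. This gives \eqref{m1}. By
H\"older's inequality, a product of $j\in[2,6]$ brackets satisfies
\begin{equation}\label{m4}
\|[h_1]\cdots[h_j]\|_1\lesssim\theta^2\lambda^{3(j-2)/2}\prod_i|h_i|_0 .
\end{equation}
Apply \eqref{m1} and \eqref{m4} to the three terms of $\I[h]$ to get \eqref{m2}. For $m=0$, use
$\|\eps[h']\|_1\lesssim\theta^2\sup_z\av{|h'|}$ in the last term. Finally,
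$\sup[h]^4\le[h]_0^4+4\int_0^\zeta|[h]^3\frac d{dt}[h]|\,dt$ and $\zeta\le t_*\theta^{-2}$. So
\eqref{m2} and \eqref{m4} give \eqref{m3}.
\end{proof}

\subsubsection{Recollisions}

Let $\F_t$ be generated by $V_0$ and by the initial data of the scatterers that have come within
distance one of $X$ up to time $t\wedge\zeta$. For $t<\zeta$ define the explored set
\[
S=S_t=\{(x,w):\ |X_t+x-rw-X_{t-r}|\le1\text{ for some }r\in[0,t]\}.
\]
A scatterer belongs to $S_t$ at time $t$ exactly when it has already come within distance one: look
at the last time it did. The other scatterers have moved freely and have had no influence. By
Lemma~\ref{lem:stop}, $\omega_t|_S$ is $\F_t$-measurable, and given $\F_t$ the configuration
$\omega_t|_{S^c}$ is Poisson with intensity $\mu|_{S^c}$. In particular
\begin{equation}\label{cond}
\E([h]\,|\,\F_t)=[h\one_S].
\end{equation}

Now start the dynamics from $(v,\omega)$ and run it backwards. Stop after a time $t$, or earlier if
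its own process $Z$ reaches modulus $3K$. Let $S^-(v,\omega)$ be the set that it explores. Let
$\E^-$ denote expectation with $v$ uniform in $\{|v|\le K\}$ and $\omega\sim\Pi$, and put
\[
\mathsf m(h)=\sup_t\E^-\av{|h|\one_{S^-}}.
\]

\begin{lemma}\label{lem:back}
The process $[h\one_S]$ satisfies \eqref{m1}. Moreover
\[
\|\av{h\one_S}\|_1\lesssim\mathsf m(h),\qquad
\|[h\one_S]\|_1\lesssim\frac{\theta^2}\eps\,\mathsf m(h),\qquad
\|[h\one_S]\|_2\lesssim\theta\,\mathsf m(h^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
On $\{t<\zeta\}$ the backward dynamics from $(V_t,\omega_t)$ retraces the forward one and is not
stopped early. So $S_t=S^-(V_t,\omega_t)$. By Lemma~\ref{lem:dens} it suffices to prove the bounds
under $\E^-$, with $S^-$ in place of $S$. Under $\E^-$ the set $S^-$ is a stopping set. By
Lemma~\ref{lem:stop}, $[h\one_{S^-}]$ is a conditional expectation of $[h]$, and the conditional
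variance is $\theta^2\av{h^2(1-\one_{S^-})}$. This gives \eqref{m1} and
$\E^-[h\one_{S^-}]^2=\theta^2\E^-\av{h^2\one_{S^-}}$. Applied to $|h|$, it also gives
$\E^-\int_{S^-}|h|\,d\omega=\E^-\int_{S^-}|h|\,d\mu$, whence the $L^1$ bound.
\end{proof}

Define
\[
u_0=\lambda^{1-2\delta},\quad \rho(u)=(u_0^2+|u|^2)^{1/2},\quad
\tau(u)=\lambda^{-3\delta}/\rho(u),\quad r_0=\tau(0)=\lambda^{-1-\delta}.
\]
Let $\mathcal Z$ be an auxiliary centered Gaussian vector with covariance $\frac23D(v)$, and set
\[
\varpi(x,w,v)=\PP\big(|x+\tau(u)u+\theta\tau(u)^{3/2}\mathcal Z|\le1\big).
\]
The next lemma is proved after the theorem.

\begin{lemma}\label{lem:vol}
For every fixed $C$ and for $1\le s\le\lambda^{-1/2}$,
\[
\mathsf m\big((1+|w|)^C\one_{|x+su|\le1}\big)\lesssim s^{-3},\qquad
\mathsf m\big((1+|w|)^C\varpi\big)\lesssim\lambda^{3+\delta/2}.
\]
\end{lemma}

\subsubsection{The corrector}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
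Write $A\simeq A'$ if $|\E\int_0^\sigma(A-A')dt|\lesssim\lambda^c$ for all stopping times
$\sigma\le\zeta$, with an absolute $c>0$. We use three rules.
\begin{itemize}
\item If $\|A\|_1\lesssim\theta^2\lambda^c$, then $A\simeq0$.
\item $A\simeq\E(A_t|\F_t)$.
\item If $\E\sup_{t\le\zeta}|A|\lesssim\lambda^c$, then $\dot A\simeq0$.
\end{itemize}
For a product of brackets $P=\prod[h_i]$ let $P^s=\prod[h_i^s]$. By \eqref{motion},
$\frac d{dt}P^s=\partial_sP^s+\I P^s$. Therefore
\begin{equation}\label{flow}
P=P^{s_1}+\int_0^{s_1}\I P^s\,ds-\frac d{dt}\int_0^{s_1}P^s\,ds .
\end{equation}
We shall take $s_1$ equal to $\tau_1=\lambda^{-7/20}$ or $\tau_2=\lambda^{-1/8}$.

\step{Step 1: definition of the corrector.}
Fix a smooth $\varphi(z)$. Let $\widetilde\nabla=\nabla_v-\nabla_w-\nabla U(w)\partial_\Sigma$ and
$\alpha=\widetilde\nabla\varphi$, so that $\frac d{dt}\varphi(Z)=[\alpha\cdot\nabla\Phi]$. Put
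\[
p_s(x,u;v)=\E\,\nabla\Phi(x+su+\theta s^{3/2}\mathcal Z),\qquad
\chi=\alpha\cdot\int_0^{\tau(u)}p_s\,ds .
\]
The Gaussian average is the operator $\exp(\frac13\theta^2s^3D(v):\nabla_x^2)$. Hence
\begin{equation}\label{kolm}
\partial_sp_s=u\cdot\nabla_xp_s+\theta^2D(v):\nabla_u^2p_s .
\end{equation}
A derivative of $\chi$ in $u$ costs at most $\tau+\rho^{-1}\la\rho^{-1}$. A derivative falling on
$D(v)$ costs $\theta^2\tau^3\la1$. Thus, for $1\le p\le\infty$,
\begin{equation}\label{chi}
\|\nabla_x^i\nabla_{w,z}^j\chi\|_{L^p(dx)}\la(1+|w|)^C\rho(u)^{-1-j}.
\end{equation}
Let $k=\nabla_z\chi$, $H=\nabla_z^2\chi$ and $l=\nabla\Phi\cdot\nabla_w\chi$. Integrating
\eqref{chi} in $w$ we find, for $0\le s\le2\tau_1$,
\begin{equation}\label{sizes}
\begin{gathered}
|\psi^s|_1+|\chi|_1\la1,\qquad |k^s|_1+|l^s|_1+|\nabla_xk^s|_0\la\lambda^{-1/2},\qquad
|H^s|_1\la\lambda^{-3/2},\\
|\nabla_{w,z}\psi^s|_0\la\tau_1,\qquad
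|\nabla_{w,z}k^s|_0+|\nabla_{w,z}l^s|_0\la\lambda^{-3/2},\qquad
|\nabla_{w,z}H^s|_0\la\lambda^{-5/2}.
\end{gathered}
\end{equation}
By \eqref{m3}, $\frac d{dt}[\chi]\simeq0$. Adding this to $\frac d{dt}\varphi(Z)$ gives
\begin{equation}\label{first}
\frac d{dt}\varphi(Z)\simeq[\alpha\cdot\nabla\Phi+u\cdot\nabla_x\chi]+[\psi]\cdot[k]
-\theta^2\av l-\eps[l].
\end{equation}

\step{Step 2: $\eps[l]\simeq0$.}
Apply \eqref{flow} with $s_1=\tau_1$. The time derivative is negligible by \eqref{m3}. By
\eqref{m2} the term with $\I$ has norm $\la\eps\tau_1\theta^2\lambda^{-3/2}$. By \eqref{cond} the
remaining term may be replaced by $\eps[l^{\tau_1}\one_S]$. Since $l$ is supported in $|x|\le1$,
Lemmas~\ref{lem:back} and \ref{lem:vol} and the Cauchy--Schwarz inequality give
\[
\|\eps[l^{\tau_1}\one_S]\|_1\la\theta^2\lambda^{-1/2}\tau_1^{-3/2}=\theta^2\lambda^{1/40}.
\]

\step{Step 3: the quadratic term.}
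Apply \eqref{flow} to $P=[\psi]\cdot[k]$ with $s_1=\tau_1$. The time derivative contributes
$\la\tau_1\lambda^{3/2}\lambda^{-1/2}$, by \eqref{m3}. Next,
\[
\E(P^{\tau_1}|\F_t)=\theta^2\av{\psi\cdot k}+[\psi^{\tau_1}\one_S]\cdot[k^{\tau_1}\one_S]
-\theta^2\av{\psi^{\tau_1}\cdot k^{\tau_1}\one_S}.
\]
The last two terms again have norm $\la\theta^2\lambda^{-1/2}\tau_1^{-3/2}$.

To expand $\I P^s$, use $\nabla_vk^s=(\nabla_vk)^s-s\nabla_xk^s$. The term
$[k^s]\cdot\I[\psi^s]$ and the term containing $s\nabla_xk^s$ have norm
$\la\theta^2\lambda\tau_1$. By \eqref{chi}, $\av{|\nabla_wk^s|}\la\tau_1$. So the two terms
containing $\nabla_wk^s$ have norms $\la\theta^3\tau_1$ and $\la\eps\theta^2\lambda^{-3/2}$. All of
these remain negligible after integration over $s\le\tau_1$. We are left with
\begin{equation}\label{quad}
[\psi]\cdot[k]\simeq\theta^2\av{\psi\cdot k}+\int_0^{\tau_1}[\psi^s]\otimes[\psi]:[H^s]\,ds .
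\end{equation}

\step{Step 4: the cubic term.}
Apply \eqref{flow} with $s_1=\tau_2$ to the integrand in \eqref{quad}. After integration in $s$,
the time derivative contributes $\la\tau_1\tau_2\lambda^{9/4}\lambda^{-3/2}$. The term with $\I$
has norm
\[
\la\tau_1\tau_2\,\theta^2\lambda^3\lambda^{-5/2}=\theta^2\lambda^{1/40}.
\]
Let $h_1,h_2,h_3$ be components of $\psi^{s+\tau_2}$, $\psi^{\tau_2}$, $H^{s+\tau_2}$. Then
\[
\E\big([h_1][h_2][h_3]\,\big|\,\F_t\big)=\prod_i[h_i\one_S]
+\theta^2\sum\av{h_ih_j\one_{S^c}}[h_m\one_S]+\eps\theta^2\av{h_1h_2h_3\one_{S^c}},
\]
where the sum is over the three splittings $\{i,j\}\cup\{m\}$ of $\{1,2,3\}$.

Interpolation between $L^2$ and $L^6$ in Lemma~\ref{lem:back} gives
$\|[\psi^r\one_S]\|_3\lesssim\theta^{2/3}\lambda^{1/2}r^{-3/4}$ for $1\le r\le2\tau_1$. So the
first term, integrated in $s$, has norm
\[
\la\theta^2\tau_2^{-3/4}\tau_1^{1/4}=\theta^2\lambda^{1/160}.
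\]
By \eqref{chi}, $\av{(1+|w|)^C|H|}\la1$. Hence the terms with $h_3$ inside an average contribute
$\la\theta^2(\theta+\eps)\tau_1$. In the remaining term we may drop $\one_{S^c}$. Indeed
$\|\av{h_1h_2\one_S}\|_2\lesssim(s+\tau_2)^{-3/2}$ and $\|[h_3\one_S]\|_2\la1$, so the error is
$\la\theta^2\tau_2^{-1/2}$. By \eqref{cond}, the integral in \eqref{quad} is therefore equivalent to
\[
\theta^2\int_0^{\tau_1}\av{\psi^s\otimes\psi}:[H^{s+\tau_2}]\,ds .
\]
Now $|\av{\psi^s\otimes\psi}|\lesssim(1+s)^{-3}$, $\|[H]\|_2\la1$, and
$|H^{s+\tau_2}-H|_0\le2\tau_1|u\cdot\nabla_xH|_0\la\tau_1\lambda^{-1/2}$. So we may replace this
expression by $\theta^2[\mathcal D:H]$, where $\mathcal D=\int_0^\infty\av{\psi^s\otimes\psi}ds$.
By \eqref{planch}, the $(v,v)$ block of $\mathcal D$ is $D$. Thus \eqref{first} becomes
\begin{equation}\label{second}
\frac d{dt}\varphi(Z)\simeq
\big[\alpha\cdot\nabla\Phi+u\cdot\nabla_x\chi+\theta^2\mathcal D:\nabla_z^2\chi\big]
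+\theta^2\av{\nabla\Phi\cdot\widetilde\nabla\chi}.
\end{equation}

\step{Step 5: the linear term.}
In $\theta^2\mathcal D:\nabla_z^2\chi$, consider the terms where at most one derivative acts through
the variable $u$. Their brackets have norm $\la\theta^3\lambda^{-1/2}$ and are negligible. By
\eqref{kolm}, the rest of the kernel in \eqref{second} equals
\[
q=\alpha\cdot\Big(p_s+\theta^2D:\big(2\nabla\tau\otimes\nabla_up_s+\nabla^2\tau\;p_s
+\nabla\tau\otimes\nabla\tau\;\partial_sp_s\big)\Big)\Big|_{s=\tau(u)} .
\]
We have $|\nabla^j\tau|\lesssim\tau\rho^{-j}$, $\theta^2\tau^2\le\rho$ and $\tau\rho\ge1$.
Consequently $|q|+q^2\lesssim(1+|w|)^C\varpi$, with no loss of powers of $\lambda^\delta$.
Lemmas~\ref{lem:back} and \ref{lem:vol} give
\[
\|[q\one_S]\|_1\lesssim\min\Big(\theta\lambda^{\frac32+\frac\delta4},\
\frac{\theta^2}\eps\lambda^{3+\frac\delta2}\Big)\lesssim\theta^2\lambda^{\delta/4}.
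\]
Here we use the first bound if $\theta^2\ge\eps$ and the second otherwise. By \eqref{cond},
$[q]\simeq0$.

\step{Step 6: conclusion.}
The last average in \eqref{second} is $\int\widetilde\nabla\cdot(B_\eps\alpha)\,g\,dw$, where
$B_\eps=\int_0^{\tau(u)}\int\nabla\Phi\otimes p_s\,dx\,ds$. We compare it with
\[
\widetilde\G\varphi(z)=\kappa\int\widetilde\nabla\cdot\big(B(u)\widetilde\nabla\varphi\big)\,g(w)\,dw .
\]
On $\{|u|\le\lambda^{1/2}\}$ both integrands are $\la|u|^{-2}$, so this region contributes
$\la\lambda^{1/2}$. Elsewhere $\tau|u|\ge2$ and $\tau\la\lambda^{-1/2}$. By \eqref{planch},
$B_\eps$ then differs from $\kappa B$ only through the Gaussian average. The difference and its
first derivatives are $\la\theta^2\lambda^{-5/2}\le\lambda^{1/2}$. Hence
\[
\frac d{dt}\varphi(Z)\simeq\theta^2\widetilde\G\varphi(Z).
\]
The operator $\widetilde\G$ has bounded continuous coefficients, and it equals $\G$ on functions of
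$v$. Lemma~\ref{lem:mart}, applied to $Z_{Tt}$, proves the theorem for fixed $\Phi$.

All constants in this subsection, including those in the proof of Lemma~\ref{lem:vol}, are bounded
by a fixed power of $1+\|\Phi\|_{C^{N_0}}$ for some absolute $N_0$. Every error term and every
smallness condition gains a fixed power of $\lambda$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
\textit{Step 1: oscillation of the velocity.}
Let $\eta=\delta/4$, and start from a bounded velocity $v$ and $\omega\sim\Pi$. We claim that
\begin{equation}\label{osc}
\PP\Big(\sup_{t\le\lambda^{-1+\eta}}|V_t-v|>\lambda^{1-\eta}\Big)\lesssim\lambda^{10}.
\end{equation}
Let $d(y,w)$ be the time that $y+su$, $0\le s\le1/\lambda$, spends in the ball of radius $3$. With
$u_j=w_j-v$ and $d_j=d(y_j,w_j)$, put
\[
I(y,t)=\eps\sum_j\int_0^t\nabla\Phi(y_j+su_j-y)\,ds,\quad
M_1=\sup_{|y|\le1,\ t\le1/\lambda}(|I|+|\nabla_yI|),\quad M_2=\eps^2\sum_jd_j^3 .
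\]
We have $d\le\min(1/\lambda,6/|u|)$ and $\int d\,dy\lesssim1/\lambda$. So
$\av{d^2}+\av{d^3}\lesssim1/\lambda$. By \eqref{rosenthal}, $M_2$ is $O(\lambda^2)$ in every
$L^p$. Likewise $I$, $\nabla_yI$ and their first derivatives are
$O(\theta\lambda^{-1/2}+\eps/\lambda)=O(\lambda)$ in every $L^p$. Sobolev's inequality on unit cubes
shows that $M_1$ is $O(\lambda^{1-1/p})$ in $L^p$. Therefore $M_1+M_2\le\lambda^{1-\eta/2}$ except
with probability $O(\lambda^{10})$.

Suppose that $t\le\lambda^{-1+\eta}$ and that $e_s=X_s-vs$ has stayed in the unit ball up to time
$t$. Each scatterer is within $C\eps\lambda^{-2}\le1$ of its free line. So it interacts only during
an interval of length $d_j$, in which it deviates from its free line by $O(\eps d_j^2)$. Hence
\[
V_t-v=\int_0^t(\partial_tI)(e_s,s)\,ds+O(M_2)
=I(e_t,t)-\int_0^t\nabla_yI(e_s,s)(V_s-v)\,ds+O(M_2).
\]
Since $M_1t\le1/2$, this gives $\sup_{s\le t}|V_s-v|\lesssim\lambda^{1-\eta/2}$ and $|e_t|<1/2$.
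A continuity argument proves \eqref{osc}.

For the backward dynamics, freeze the velocity after the stopping time and set
\[
\Delta_r=\sup_{r'\le r}|V_{-r'}-v|,\qquad \xi_r=\int_0^r(V_{-r'}-v)\,dr' .
\]
Time reversal only replaces $g(w)$ by $g(-w)$, so Lemma~\ref{lem:dens} applies to this dynamics. It
gives the first bound below. It also allows us to use \eqref{osc} on consecutive intervals of length
$\lambda^{-1+\eta}$, which gives the other two:
\begin{equation}\label{Delta}
\E^-\Delta_r\lesssim\theta r,\qquad \E^-\Delta_r\lesssim\lambda^{2-\delta/2}(r_0+r),\qquad
\PP^-\big(\Delta_{r_0}>2\lambda^{1-3\delta/2}\big)\lesssim\lambda^9 .
\end{equation}

\step{Step 2: volumes.}
If $(x,w)\in S^-$, the curve $r\mapsto x-ru+\xi_r$ enters the unit ball. Its speed is at most
$|u|+\Delta_r$. So
\[
\one_{S^-}(x,w)\le\one_{|x|\le2}+\int_0^\infty(|u|+\Delta_r)\one_{|x-ru+\xi_r|\le2}\,dr .
\]
For a map $\Xi:\R^3\to\R^3$ let $E_r=\{u:|\Xi(u)+ru-\xi_r|\le3\}$. Then the Lebesgue measure of
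$S^-\cap\{|x+\Xi(u)|\le1\}$ is at most a constant times
\begin{equation}\label{volume}
|E_0|+\int_0^\infty|E_r|\Big(\Delta_r+\sup_{u\in E_r}|u|\Big)dr .
\end{equation}
Since $(1+|w|)^Cg$ is bounded, it suffices to estimate the expectation of \eqref{volume}.

For $\Xi(u)=su$ we have $|E_r|\lesssim(s+r)^{-3}$, and $|u|\le\Delta_r+3/(s+r)$ on $E_r$. By
\eqref{Delta} the expectation is $\lesssim s^{-3}+\theta/s\lesssim s^{-3}$.

For the second bound take $\Xi(u)=\tau(u)u+\theta\tau(u)^{3/2}\mathcal Z$. Up to an error
$O(\lambda^9)$ we may assume $|\mathcal Z|\le\lambda^{-\delta}$ and
$\Delta_{r_0}\le2\lambda^{1-3\delta/2}$. On $E_r$,
\[
|u|\le\Delta_r+\frac{3+\theta\tau^{3/2}|\mathcal Z|}{\tau+r},\qquad
\theta\tau^{3/2}|\mathcal Z|\le\lambda^{-5\delta/2}.
\]
If $r\le r_0$, this gives $|u|\le3\lambda^{1-3\delta/2}+3\lambda^{3\delta}\rho(u)$, and hence
$|u|\le u_0$. So $E_r$ lies in the convex set $\mathcal C_r$, defined as $\{|u|\le u_0\}$ for
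$r\le r_0$ and as $\R^3$ for $r>r_0$. On $\mathcal C_r$ we have $\tau+r\ge(r_0+r)/2$.

The map $\tau(u)u$ is the gradient of the convex function $\lambda^{-3\delta}\rho$, whose Hessian is
at least $r_0/3$ on $\{|u|\le u_0\}$. The derivative of $\theta\tau^{3/2}\mathcal Z$ is
$O(\lambda^{-1-\delta/2})=o(r_0)$. Thus $u\mapsto\Xi(u)+ru$ is strongly monotone on $\mathcal C_r$
with constant $(r_0+r)/4$, and $|E_r|\lesssim(r_0+r)^{-3}$. By \eqref{Delta}, the expectation of
\eqref{volume} is
\[
\lesssim\lambda^{-5\delta/2}r_0^{-3}+\lambda^{2-\delta/2}r_0^{-1}=2\lambda^{3+\delta/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\Phi_R=\Phi\,\vartheta(\cdot/R)$. Then $|\hat\Phi_R|\lesssim R^{3-a}$, and three integrations
by parts give $|\hat\Phi_R-\hat\Phi|\lesssim R^{-a}|k|^{-3}$. Hence
\[
\kappa(\Phi_R)^{1/2}=\Big(\pi^2\int_{1/R}^\infty r^3|\hat\Phi|^2dr\Big)^{1/2}+O(R^{1-a}).
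\]
Put $c_R=1$ if $a>1$ and $c_R=\log R$ if $a=1$. Then $\kappa(\Phi_R)/c_R$ tends to the asserted
$\kappa$. Dividing lengths and times by $R$ gives \eqref{newton} with density $nR^3$, coupling
$\eps\sqrt{c_R}/R$ and potential $Rc_R^{-1/2}\Phi_R(R\,\cdot)$. This potential has $C^{N_0}$ norm
$O(R^{N_0+1})$, and its constant is $\kappa(\Phi_R)/c_R$. The new value of $\theta^2$ is
$\theta^2Rc_R$. Theorem~\ref{thm:short} applies if $c_1$ is small.
\end{proof}

\subsection{Long range and Coulombian interactions}

Now every scatterer interacts at all times, so no part of the gas is unexplored. We replace
\eqref{cond} by an integration by parts in the initial positions, in the spirit of Bismut \cite{Bi}.
We vary these positions in directions that leave the state of the tagged particle exactly unchanged
on a grid of past times. In this way the instability of the flow never enters. The dyadic
decomposition follows the explanation of the Coulombian logarithm in \cite{NVW}.

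Put $\LL=\log T$, and note that $\theta\le T^{-1/2}$. In this subsection $\la$ means $\lesssim$ up
to a fixed power of $\LL$, and $\tilde O$ is the corresponding $O$ symbol. Finitely many errors of
the form $O(\eps T^C)$ will occur, with $C$ absolute. We choose $N_1$ so that all of them are
$O(T^{-30})$.

\subsubsection{Decomposition of the force}

Take a smooth radial dyadic partition of unity $1=\sum_\ell m_\ell+m_\infty$ in Fourier space, with
$\ell=1,2,4,\dots\le T$. The function $m_\ell\ge0$ is supported in $1/(2\ell)\le|k|\le2/\ell$,
except that $m_1$ is supported in $|k|\ge1/2$ and $m_\infty$ in $|k|\le2/T$. In estimates,
$\ell=\infty$ is read as $\ell=T$. Let $\hat\Phi_\ell=m_\ell\hat\Phi$. By \eqref{decay},
$|\nabla^j\Phi_\ell(x)|\lesssim(\ell+|x|)^{-a-j}$. For finite $\ell$ this bound improves by any
power of $(1+|x|/\ell)^{-1}$.

Let $F_\ell$ be the field $F$ of \eqref{split} with $\Phi_\ell$ in place of $\Phi$. The covariance
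of $F_\ell(x,t)$ and $F_{\ell'}(x',t')$ is $\theta^2R_{\ell\ell'}(x-x',t-t')$, where
\[
R_{\ell\ell'}(x,r)=\iint k\otimes k\;m_\ell m_{\ell'}|\hat\Phi|^2e^{ik\cdot(x-rw)}g(w)\,dk\,dw .
\]
It vanishes unless the two scales are equal or adjacent. Put $R_\ell=\sum_{\ell'}R_{\ell\ell'}$. We
work in $\Q=\{|x|\le C_1T,\ 0\le t\le C_1T\}$, with $C_1=C_1(K,t_*)$ large. By (G2), for
$|r|\le C_1T$,
\begin{equation}\label{cov}
|\nabla_x^jR_{\ell\ell'}(x,r)|\lesssim\ell^{1-2a-j}e^{-c(|r|/\ell)^\gamma}.
\end{equation}
As in \eqref{planch}, for finite $\ell$,
\begin{equation}\label{Dl}
D_\ell(v):=\int_0^\infty R_\ell(rv,r)\,dr=\kappa_\ell\,(B*g)(v),\qquad
\kappa_\ell=\pi^2\int_0^\infty r^3m_\ell|\hat\Phi|^2dr .
\end{equation}

Let $\N(\omega)$ be the least number for which the following bounds hold, for all scales and all
$(x,t),(x',t')\in\Q$:
\begin{align}
&|\nabla^jF_\ell(x,t)|\le\N\,\LL\,\theta\,\ell^{\frac12-a-j}\qquad(j\le2),\label{Na}\\
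&\Big|\eps^2\!\int\nabla^i\Phi_\ell(y+wt-x)\otimes\nabla^j\Phi_{\ell'}(y+wt'-x')\,d(\omega-\mu)\Big|
\le\N\eps\qquad(2\le i+j\le5),\label{Nb}\\
&\eps^2\sum_j(1+|w_j|)^5(1+|y_j|)^{-4}\le\N .\label{Nc}
\end{align}
Then $\PP(\N>1)=O(T^{-p})$ for every $p$. Indeed, by \eqref{rosenthal}, the left side of \eqref{Nc}
is $O(\theta^2)$ in every $L^p$. The integral in \eqref{Nb} and its derivatives are $O(\eps\theta)$
in every $L^p$, and Sobolev's inequality gives uniformity. For \eqref{Na}, apply Bernstein's
inequality on a grid of mesh $T^{-5}$; the failure probability at each point is
$O(e^{-c\LL^2})$. Between grid points use that the derivatives are bounded by one, except with
probability $O(T^{-p})$, again by \eqref{rosenthal} and Sobolev's inequality.

Given a piecewise continuous path $X$ with graph in $\Q$, solve the equations for the scatterers and
define $\M_t(X)$ by \eqref{split}. On $\{\N<3\}$,
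\begin{equation}\label{memory}
\M_t(X)=\theta^2\sum_\ell\int_0^tr\,\dv R_\ell(X_t-X_{t-r},r)\,dr+O(\eps T^C).
\end{equation}
The error bound also holds for the first two derivatives in $X$, in the supremum norm. To see this,
note that the deviation $\eta_j=Y_j-y_j-w_jt$ solves
\[
\eta_j(t)=-\eps\int_0^t(t-t')\nabla\Phi(y_j+w_jt'+\eta_j(t')-X_{t'})\,dt' .
\]
This is a contraction, since $\eps T^2\ll1$. So $\eta_j$ and its derivatives in $(X,y_j)$ are
bounded by $\eps T^C(1+|w_j|)^2(1+|y_j|)^{-2}$. The $j$th term of $\M_t$ is therefore
\[
-\eps^2\int_0^t(t-t')\nabla^2\Phi(y_j+w_jt-X_t)\nabla\Phi(y_j+w_jt'-X_{t'})\,dt'
+O\Big(\eps^3T^C\frac{(1+|w_j|)^4}{(1+|y_j|)^{4}}\Big),
\]
and likewise for its derivatives. Summing with \eqref{Nb} and \eqref{Nc} gives \eqref{memory}. By
\eqref{cov}, $\M$ and its first two derivatives in $X$ are $\tilde O(\theta^2)$.

\subsubsection{Decoupling from the past}

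Let $\tau_0=\LL^{3/\gamma}$, $t_i=i\tau_0$ and $Z_i=(X_{t_i},V_{t_i})$. From now on $\F_t$ is
generated by the $Z_i$ with $t_i\le t$, and $\zeta$ is the first $t_i$ with $|V_{t_i}|\ge K$ or
$t_i\ge t_*T$. Let $\E'$ denote expectation conditioned on $\{\N\le1\}$. On this event the solution
exists up to $\zeta$, stays in $\Q$, and satisfies $|\dot V|\la\theta$. The following lemma is proved
after the theorem.

\begin{lemma}\label{lem:dec}
Let $G$ be a function of $Z_0,\dots,Z_m$ with $|G|\le\one_{t_m<\zeta}$. Let $x,x'$ be continuous
functions of $Z_0,\dots,Z_m$ such that $(x,t),(x',t')\in\Q$. Let $\ell,\ell'$ be finite scales.
\begin{itemize}
\item[(i)] If $m=0$ or $t-t_m\ge\ell\,\LL^{2/\gamma}$, then
\begin{gather*}
\E'[GF_\ell(x,t)]=O(T^{-10}),\\
\E'\big[G\big(F_\ell(x,t)\otimes F_{\ell'}(x',t')-\theta^2R_{\ell\ell'}(x-x',t-t')\big)\big]=O(T^{-10}).
\end{gather*}
The second estimate also holds with one spatial derivative on either field and the corresponding
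derivative on $R_{\ell\ell'}$.
\item[(ii)] If $t\ge t_m$, then
\[
|\E'[GF_\ell(x,t)]|\la T^{-1}(T/\ell)^3e^{-c((t-t_m)/\ell)^\gamma}+T^{-10}.
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
For a finite scale $\ell$, let $t^\ell$ be the last grid time not exceeding $t-\ell\tau_0$, or $0$
if there is none. Put
\[
X_t^\ell=X_{t^\ell}+(t-t^\ell)V_{t^\ell},\qquad \xi_\ell(t)=F_\ell(X_t^\ell,t),\qquad
\bar V_t=V_{t\wedge\zeta}.
\]
All $L^p$ norms refer to $\E'$.

\step{Step 1: increments up to logarithms.}
Let $\Gamma_2$ be the best constant in
$\|\bar V_t-\bar V_{t'}\|_{L^2}\le\Gamma_2(|t-t'|/T)^{1/2}$. It is finite. By definition,
$\|\one_{t<\zeta}(X_t-X_t^\ell)\|_{L^2}\la\Gamma_2\ell^{3/2}T^{-1/2}$. So \eqref{Na} and
\eqref{memory} give
\begin{equation}\label{dec1}
\dot V_t=\sum_{\ell<\infty}\xi_\ell(t)+e_t,\qquad \|\one_{t<\zeta}e_t\|_{L^2}\la(1+\Gamma_2)/T .
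\end{equation}
Let $I$ be an interval of length $r$. In $\int_I\one_{t<\zeta}\xi_\ell\,dt$ replace the indicator by
$\one_{t^\ell<\zeta}$. This costs $\la\min(r,\ell)\theta\ell^{-1/2}\le\theta\sqrt r$. By
Lemma~\ref{lem:dec}(i) and \eqref{cov}, the new integral has second moment $\lesssim\theta^2r$. The
increment of $\bar V$ over $I$ therefore has norm at most
\[
\LL^C\big((r/T)^{1/2}+(1+\Gamma_2)\,r/T\big).
\]
Use this for $r/T\le\LL^{-2C}/4$, and the boundedness of $\bar V$ for larger $r$. We obtain
$\Gamma_2\la1$.

In the Coulombian case the largest scales require a bound without logarithms. Let $\Gamma(N)$ be the
supremum of $\beta^{-1}\E'|\bar V_t-\bar V_{t'}|$ over $\LL^{-N}\le\beta\le1$ and
$|t-t'|\le\beta^2T$. Then $\Gamma(N)\le\Gamma_2$ for all $N$.

\step{Claim.}
For each $N\ge0$ there is $N'$ with the following property. Let $\LL^{-N}\le\beta\le1$,
$I=[t_\circ,t_\circ+\beta^2T]$, and let $\sigma\le\zeta$ be a stopping time. Let $\varphi(v)$ be an
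$\F_{t_\circ}$-measurable function with $|\nabla^j\varphi|\lesssim\beta^{1-j}$ for $j=1,2,3$ and
$|v|\le K+1$. Then
\begin{equation}\label{claim}
\Big|\E'\int_I\one_{t<\sigma}\big(\nabla\varphi(V_t)\cdot\dot V_t-T^{-1}\G\varphi(V_t)\big)dt\Big|
\le o(\beta)+C\beta\,\LL^{-1/4}\,\Gamma(N').
\end{equation}
To prove it we separate the scales at $\ell_*=T\LL^{-2N'}$.

\step{Step 2: scales $\ell\le\ell_*$.}
Every error in this step will be, after integration over $I$ and in expectation,
\begin{equation}\label{bulkerr}
\la\beta^{-2}(\ell/T)^{1/2},
\end{equation}
with a power of $\LL$ independent of $N'$. The sum over $\ell\le\ell_*$ is then $o(\beta)$ if $N'$
is large.

Discard the first $2\ell\tau_0$ units of time in $I$, so that $t^\ell\ge t_\circ$. This costs
$\la\theta\ell^{1/2}$. For $t<\sigma$, Taylor's formula gives
\begin{gather*}
\nabla\varphi(V_t)\cdot F_\ell(X_t,t)=\nabla\varphi(V_{t^\ell})\cdot\xi_\ell(t)
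+\int_{t^\ell}^tJ(t,t')\cdot\dot V_{t'}\,dt'+\text{remainder},\\
J(t,t')=\nabla^2\varphi(V_{t^\ell})\xi_\ell(t)+(t-t')\nabla F_\ell(X_t^\ell,t)\nabla\varphi(V_{t^\ell}).
\end{gather*}
Here $|J|\la\beta^{-1}\theta\ell^{-1/2}$. By Step 1, the remainder has $L^1$ norm
$\la\beta^{-2}\theta\ell^{1/2}/T$. In the first term replace $\one_{t<\sigma}$ by
$\one_{t^\ell<\sigma}$, at a cost $\la\theta\ell^{1/2}$. It is then negligible by
Lemma~\ref{lem:dec}(i).

We modify the second term in three stages.
\begin{enumerate}
\item Replace $\one_{t<\sigma}$ by $\one_{t'<\sigma}$. This affects only
$t\in[\sigma,\sigma+2\ell\tau_0]$. For such $t$ the integral in $t'$ is
$\la\beta^{-1}\theta\ell^{-1/2}$, because $J$ is affine in $t'$ and $V$ is bounded.
\item Insert \eqref{dec1}. The term $e_{t'}$ costs $\la\beta^{-1}\theta\ell^{1/2}$.
\item In the term containing $\xi_{\ell'}(t')$, replace $\one_{t'<\sigma}$ by
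$\one_{\hat t<\sigma}$, where $\hat t=\max(t^\ell,(t')^{\ell'})$. This affects a set of pairs
$(t,t')$ of area $\la\ell\min(\ell,\ell')$. The cost is $\la\beta^{-1}\theta^2\ell$.
\end{enumerate}
Now apply Lemma~\ref{lem:dec}(i) with $t_m=\hat t$. The role of the first field is taken by
$F_\ell$ if $\hat t=t^\ell$, and by $F_{\ell'}$ otherwise. This replaces
$J(t,t')\cdot\xi_{\ell'}(t')$ by
\[
\theta^2\big(\nabla^2\varphi(V_{t^\ell}):R_{\ell\ell'}
+(t-t')\nabla\varphi(V_{t^\ell})\cdot\dv R_{\ell\ell'}\big)(X_t^\ell-X_{t'}^{\ell'},t-t').
\]
Only $\ell'\in\{\ell/2,\ell,2\ell\}$ remain. Restore the indicator $\one_{t<\sigma}$, replace
$V_{t^\ell}$ by $V_t$, and replace $X_t^\ell-X_{t'}^{\ell'}$ by $(t-t')V_t$. By Step 1 the last two
changes have $L^1$ norms $\la(\ell/T)^{1/2}$ and $\la\ell(\ell/T)^{1/2}$. Finally extend the
integral to all $t-t'>0$. By \eqref{cov}, all these errors obey \eqref{bulkerr}. By \eqref{Dl},
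$F_\ell$ thus contributes the integrand
\[
\theta^2\big(D_\ell:\nabla^2\varphi+(\dv D_\ell)\cdot\nabla\varphi\big)(V_t).
\]
In the $\ell$th term of \eqref{memory}, replace $X_t-X_{t-r}$ by $rV_t$ in the same way. This
contributes a second copy of $\theta^2(\dv D_\ell)\cdot\nabla\varphi$.

If $a>1$, then $\sum_{\ell\le\ell_*}\kappa_\ell\to\kappa(\Phi)$. If $a=1$, then
\[
\sum_{\ell\le\ell_*}\kappa_\ell\sim2\pi A^2\log\ell_*\sim2\pi A^2\cdot2\log(1/\theta).
\]
In both cases $T\theta^2\sum_{\ell\le\ell_*}\kappa_\ell\to\kappa$. So these scales produce the term
$T^{-1}\G\varphi$ in \eqref{claim}, up to $o(\beta)$.

\step{Step 3: scales $\ell>\ell_*$.}
There are $O(\log\LL)$ such scales, and each satisfies $\theta\ell^{1-a}\lesssim(T\LL)^{-1/2}$. By
\eqref{cov}, their total contribution to \eqref{memory} is $o(1/T)$.

Cover $\Q$ by $O((T/\ell)^4)$ cubes of side $\ell$, and apply \eqref{rosenthal} and Sobolev's
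inequality. Except with probability $O(\LL^{-p})$, for every $p$, we get
\[
\sup_\Q|\nabla^jF_\ell|\le\LL^{-0.49}\,T^{-1/2}\ell^{-1/2-j},\qquad j=0,1 .
\]
By \eqref{Na}, the exceptional event contributes $o(\beta)$ to the errors below. The field
$F_\infty$ contributes $O(\beta^2\LL^{-0.49})$.

For finite $\ell$, let $\tilde t$ be the last grid time before $t-\ell\LL^{0.01}$. Replace
$\one_{t<\sigma}\nabla\varphi(V_t)\cdot F_\ell(X_t,t)$ by
\[
\one_{t_\circ\le\tilde t<\sigma}\,\nabla\varphi(V_{\tilde t})\cdot
F_\ell\big(X_{\tilde t}+(t-\tilde t)V_{\tilde t},t\big),
\]
or by zero if there is no such grid time. The indicators differ for a time
$\lesssim\min(\ell\LL^{0.01},\beta^2T)$, which costs $O(\beta\LL^{-0.48})$. Changing the velocity
and the position costs $O(\beta\LL^{-0.47}\Gamma(N'))$. By Lemma~\ref{lem:dec}(ii), the new
expression has expectation $O(\LL^{-p}/T)$ for every $p$. Summing over the scales proves
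\eqref{claim}.

\step{Step 4: conclusion.}
Take $\varphi(v)=(|v-\bar V_{t_i}|^2+\beta^2)^{1/2}$ in \eqref{claim}, where $t_i$ is the last grid
time not exceeding $t_\circ$, and take $\sigma=t\wedge\zeta$ with $t\in I$. We have
$|\G\varphi|\lesssim\beta^{-1}$ and $|\bar V_{t_\circ}-\bar V_{t_i}|\la\theta$. Therefore
\[
\Gamma(N)\le C_N\big(1+\LL^{-1/4}\Gamma(N')\big).
\]
All the $\Gamma(N)$ are bounded by one fixed power of $\LL$. So finitely many iterations give
$\Gamma(N)=O(1)$ for every $N$.

Now apply \eqref{claim} with $\beta=1$ and a fixed $\varphi$, on $O(1)$ consecutive intervals. We get
\[
\E'\Big[\varphi(V_\sigma)-\varphi(V_0)-T^{-1}\int_0^\sigma\G\varphi(V_t)\,dt\Big]\to0 .
\]
Up to $\zeta$, the velocity differs by $\tilde O(\theta)$ from its value at the last grid time, which
is an adapted process. Lemma~\ref{lem:mart} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
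For $m=0$ the claims follow from the independence of $V_0$ and $\omega$, since
$\PP(\N>1)=O(T^{-p})$. Let $m\ge1$ and $t\ge t_m$. Pointwise estimates below are made on
$\{\N<3\}$.

\step{Step 1: broken trajectories.}
Fix $z_0=Z_0$. Let $z=(z_1,\dots,z_m)$, $z_i=(x_i,v_i)$, range over the open set $\mathcal U$ where
$|v_i|<K+1$ and $|x_i|<(K+2)(t_*+1)T$. For $s\in[t_i,t_{i+1})$, $i<m$, put
$X^0_s=x_i+(s-t_i)v_i$ and solve
\begin{equation}\label{broken}
X^z_s=X^0_s+\int_{t_i}^s(s-s')\big(F(X^z_{s'},s')+\M_{s'}(X^z)\big)ds' .
\end{equation}
This is a contraction in the supremum norm on $[0,t_m)$, with constant $\tilde O(\theta)$, and
$X^z-X^0=\tilde O(\theta)$. Let $\Psi_i(z,\omega)$ be the position and velocity of $X^z$ just before
$t_{i+1}$. It depends on $z$ only through $z_1,\dots,z_i$. The equations $z_{i+1}=\Psi_i(z,\omega)$,
$0\le i<m$, hold exactly when $z=(Z_1,\dots,Z_m)$. We abbreviate them as $z=\Psi(z,\omega)$.

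\step{Step 2: variations of the gas.}
For a coordinate vector $\mathbf e$, let $b=b(\ell,x,t,\mathbf e)$ be the vector field on the initial
positions $(y_j)_j$ with components
\[
b_j=\eps\,\Phi_\ell(y_j+w_jt-x)\,\mathbf e .
\]
Divergences and directional derivatives $\partial_b$ are always taken at fixed $z$. Using
\eqref{Nb},
\begin{equation}\label{divb}
\dv b=\mathbf e\cdot F_\ell(x,t),\qquad
\partial_bF_{\ell'}(x',t')=-\theta^2R_{\ell\ell'}(x-x',t-t')\mathbf e+O(\eps).
\end{equation}
The second formula also holds with a gradient in $x'$.

To move only finitely many particles, we multiply $b_j$ by $\vartheta(y_j/\mathcal R)$. By
\eqref{Nc} this changes the sums that occur by $O(\eps^{-1}T^C/\mathcal R)$. We fix $\mathcal R$ so
large that this is $O(\eps)$, and do not display the truncation or these errors.

Let $b'$ be a second field of the same type. Each derivative along $b$ or $b'$ multiplies the $j$th
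term of a sum by a further factor $\eps$. So by \eqref{Nc},
\begin{equation}\label{tiny}
\partial_{b'}\partial_bF,\quad\partial_b\M,\quad\partial_b\partial_X\M,\quad
\partial_{b'}\partial_b\M\quad\text{are }O(\eps T^C),
\end{equation}
where the path is held fixed. In the same way, $\N$ is locally Lipschitz in the moved positions and
$|\partial_b\N|\lesssim T^C$.

Put
\[
\Upsilon=\ell^{-1}e^{-c((t-t_m)/\ell)^\gamma}+T^{-20}.
\]
By \eqref{cov} and \eqref{divb}, $|\partial_bF|+|\nabla\partial_bF|\lesssim\theta^2\Upsilon$ at all
times up to $t_m$. Differentiating \eqref{broken} gives $|\partial_bX^z|\la\theta^2\Upsilon$ and
\begin{equation}\label{dPsi}
\partial_b\Psi_i=-\theta^2\int_{t_i}^{t_{i+1}}\binom{t_{i+1}-s}1
R_\ell(x-X_s^0,t-s)\mathbf e\,ds+\tilde O(\theta^3\Upsilon).
\end{equation}

\step{Step 3: compensation.}
Fix a scale $\ell_0$, independent of $T$, with $\kappa_{\ell_0}>0$. For $0\le i<m$ let $h_i$ be the
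list of the six fields $b(\ell_0,X_s^0,s,\mathbf e)$, where
$s\in\{t_i+\tau_0/3,\ t_i+2\tau_0/3\}$ and $\mathbf e$ runs over the coordinate vectors.

For any coefficients $\nu_i\in\R^6$, the derivative of $F$ and of $\nabla F$ along
$\sum\nu_i\cdot h_i$ is $O(\theta^2|\nu|_\infty)$, since \eqref{cov} is summable over the grid. So
the computation leading to \eqref{dPsi} applies to this field, with $|\nu|_\infty$ in place of
$\Upsilon$. The function $r\mapsto R_{\ell_0}(rv,r)$ is even, and $R_{\ell_0}(\cdot,r)$ is
$O(T^{-p})$ for $|r|\ge\tau_0/3$. Hence the matrix $\mathsf J=(\partial_{h_j}\Psi_i)_{i,j}$ equals
$\theta^2(\mathsf J_0+\tilde O(\theta))$ in the operator norm for $|\cdot|_\infty$. Here
$\mathsf J_0$ is block diagonal, with blocks
\[
-2\begin{pmatrix}2\tau_0/3&\tau_0/3\\1&1\end{pmatrix}\otimes D_{\ell_0}(v_i).
\]
Therefore $\mathsf J$ is invertible and $\|\mathsf J^{-1}\|\la\theta^{-2}$. Define
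$\nu=\mathsf J^{-1}\partial_b\Psi$. Then $b-\sum\nu_i\cdot h_i$ annihilates $\Psi(z,\cdot)$. By
\eqref{dPsi},
\begin{equation}\label{nu}
\nu_i=\nu_i^0(z_i,x)+\tilde O(\theta\Upsilon),\qquad
\ell^j|\nabla_x^j\nu_i^0|\la\Upsilon\quad(j\le2).
\end{equation}
Here $\nu_i^0$ is obtained from $\mathsf J_0$ and the explicit term in \eqref{dPsi}. It does not
depend on $\omega$.

Let $h$ be one of the fields in $h_i$. Differentiate \eqref{broken} once more, along $h$. Each source
term is either of the type \eqref{tiny}, or is controlled by a product of two first variations, of
sizes $\tilde O(\theta^2)$ and $\tilde O(\theta^2\Upsilon)$. So
$|\partial_h\partial_b\Psi|_\infty\la\theta^4\Upsilon$, and similarly
$\|\partial_h\mathsf J\|\la\theta^4$. It follows that
\begin{equation}\label{dnu}
|\partial_h\nu|_\infty\la\theta^2\Upsilon .
\end{equation}

\step{Step 4: integration by parts.}
Let $P$ be $1$, or a component of $F_{\ell'}(x',t')$ or of its gradient. Let $\Theta$ be smooth,
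equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\mathsf h(z,\omega)=\Theta(\N)\,P\,\Big(b-\sum_i\nu_i\cdot h_i\Big).
\]
Condition on the particles outside the ball of radius $\mathcal R$, and on the number and the
velocities of those inside. The positions of the latter are then independent and uniform. The field
$\mathsf h(z,\cdot)$ is Lipschitz, has no boundary flux, and annihilates $\Psi(z,\cdot)$. So, for
every mollifier $\varrho$ on $\R^{6m}$ and every $G\in C_c(\mathcal U)$,
\[
\E\int_{\mathcal U}G(z)\,\varrho\big(z-\Psi(z,\omega)\big)\dv\mathsf h(z,\omega)\,dz=0 .
\]
The map $z\mapsto z-\Psi(z,\omega)$ is triangular, injective and volume preserving. The function
$\dv\mathsf h$ is bounded, and continuous in $z$. Letting $\varrho$ tend to a Dirac mass gives
\[
\E\big[G(Z)(\dv\mathsf h)(Z,\omega)\big]=0 .
\]
This identity extends to bounded measurable $G$ vanishing outside $\mathcal U$, and can be averaged
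over $Z_0$. Since $|\dv\mathsf h|\lesssim T^C$, the event $\{\N>1\}$ contributes $O(T^{-p})$. We
arrive at
\begin{equation}\label{ibp}
\E'\big[G(P\dv b+\partial_bP)\big]
=\E'\Big[G\sum_i\big(P\,\nu_i\cdot\dv h_i+\nu_i\cdot\partial_{h_i}P+P\,\partial_{h_i}\!\cdot\nu_i\big)\Big]
+O(T^{-20}).
\end{equation}
The right side is $\la T\Upsilon$. In case (i) we have $\Upsilon\lesssim T^{-20}$, so \eqref{divb}
gives the claim. To place a derivative on $F_\ell$, use that derivative of $\Phi_\ell$ in the
definition of $b$.

\step{Step 5: proof of (ii).}
Take $P=1$ in \eqref{ibp}. We have $m\lesssim T$, $\theta^2T\le1$ and $|\dv h_i|\la\theta$. By
\eqref{nu} and \eqref{dnu}, the right side equals $\E'[GM(x)]+\tilde O(\Upsilon)$, where
\[
M(y)=\sum_{i<m}\one_{t_i<\zeta}\,\nu_i^0(Z_i,y)\cdot\dv h_i .
\]
Fix a deterministic $y$ and expand $M(y)^2$. The entries of $\dv h_i$ are values of $F_{\ell_0}$ at
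times at least $t_i+\tau_0/3$. So the off-diagonal terms are negligible, by (i) and \eqref{cov}. The
diagonal terms give $\E'M(y)^2\la T\theta^2\Upsilon^2\le\Upsilon^2$. The same bound holds for
$\ell^j\nabla^jM(y)$, $j\le2$. Sobolev's inequality at scale $\ell$ now gives
\[
\E'\sup_{|y|\le C_1T}|M(y)|\la(T/\ell)^{3/2}\Upsilon,
\]
which proves (ii).
\end{proof}

\appendix

\section{Properties of Poisson configurations}

For $p\ge2$, Rosenthal's inequality for Poisson integrals states that
\begin{equation}\label{rosenthal}
\Big\|\int h\,d(\omega-\mu)\Big\|_{L^p(\Pi)}\le C_p\big(\|h\|_{L^2(\mu)}+\|h\|_{L^p(\mu)}\big)
\le 2C_p\big(\|h\|_{L^2(\mu)}+\|h\|_\infty\big).
\end{equation}
Bernstein's inequality bounds the probability that the modulus of this integral exceeds $r$ by
$2\exp(-c\min(r^2/\|h\|_{L^2(\mu)}^2,\,r/\|h\|_\infty))$. We also use the Markov property for
stopping sets (see \cite{Zu}), in the following form.

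\begin{lemma}\label{lem:stop}
Let $S(\omega)$ be a measurable random subset of a fixed set of finite $\mu$-measure. Assume that
$S(\omega)$ does not change when $\omega$ is modified outside $S(\omega)$. Then, given $\omega|_S$,
the configuration $\omega|_{S^c}$ is Poisson with intensity $\mu|_{S^c}$.
\end{lemma}

\begin{proof}
The configuration $\omega|_S$ is the unique finite $\eta\subset\omega$ such that
$\eta\subset S(\eta)$ and $\omega\setminus\eta$ has no point in $S(\eta)$. By the multivariate Mecke
formula \cite{LP}, for $H\ge0$,
\[
\E H(\omega|_S,\omega|_{S^c})=\sum_{k\ge0}\frac1{k!}\int\one_{\eta\subset S(\eta)}\,
e^{-\mu(S(\eta))}\,\E H(\eta,\omega|_{S(\eta)^c})\,\mu^{\otimes k}(d\eta).\qedhere
\]
\end{proof}

\section{A criterion for convergence to a diffusion}\label{app:mart}

\begin{lemma}\label{lem:mart}
Let $\mathcal A$ be a diffusion operator on $\R^m$ with bounded continuous coefficients. Let $Z^\eps$
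be adapted c\`adl\`ag processes with a fixed, compactly supported initial law, and put
$\zeta_K=t_*\wedge\inf\{t:|Z^\eps_t|\ge K\}$. Assume the following for every large $K$, possibly
after conditioning on an event whose probability tends to one. The process is defined up to
$\zeta_K$, its jumps until then tend to zero uniformly, and for every smooth $\varphi$,
\[
\sup_{\sigma\le\zeta_K}|\E M^\varphi_\sigma|\to0,\qquad
M^\varphi_t=\varphi(Z^\eps_t)-\varphi(Z^\eps_0)-\int_0^t\mathcal A\varphi(Z^\eps_s)\,ds,
\]
where the supremum is over stopping times. Then $\limsup\PP(\zeta_K<t_*)\le CK^{-2}$ and the
processes are tight on $[0,t_*]$. Every limit is continuous and solves the martingale problem for
$\mathcal A$.
\end{lemma}

\begin{proof}
The choice $\varphi=|z|^2$ and Gronwall's lemma give the first claim. Let
$\sigma_1\le\sigma_2\le\zeta_K$ be stopping times and $E\in\F_{\sigma_1}$. Then
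$\sigma_2\one_E+\sigma_1\one_{E^c}$ is a stopping time. Hence
$\E(M^\varphi_{\sigma_2}-M^\varphi_{\sigma_1}|\F_{\sigma_1})\to0$ in $L^1$, uniformly in
$\sigma_1,\sigma_2$. Taking $\varphi=z_i$ and $\varphi=|z|^2$ gives
\[
\E|Z^\eps_{\sigma_2}-Z^\eps_{\sigma_1}|^2\le C_K\E(\sigma_2-\sigma_1)+o(1).
\]
By Aldous' criterion \cite{Al} the stopped processes are tight. Their limits are continuous because
the jumps vanish. The first claim allows us to remove the stopping, both in the tightness statement
and in the asymptotic martingale identity for $\varphi\in C_c^\infty$.
\end{proof}

\end{document}
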